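\documentclass{amsbook}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{maintheorem}{MAIN THEOREM}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\renewcommand{\labelenumi}{\rm(\alph{enumi})}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\frontmatter
\title{On Generalised Quadrangles with Regular Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{51E12, 51E24, 20E42}
\keywords{Generalised quadrangles, regular lines, axes of symmetry, Moufang quadrangles, projectivities}

\begin{abstract}
Let $\Gamma$ be a thick generalised quadrangle, finite or infinite, in which every line is regular. We show that every line of $\Gamma$ is an axis of symmetry and that $\Gamma$ is a Moufang quadrangle. Nothing is assumed about automorphisms, embeddings or the dual nets of $\Gamma$. With the classification of Tits and Weiss it follows that, up to duality, the quadrangles with regular lines are exactly those of quadratic form type, of involutory type and of indifferent type. This is the analogue for quadrangles of Ronan's characterisation of the Moufang hexagons.
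\end{abstract}
\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}

The notion of a generalised quadrangle goes back to the work of Jacques Tits on triality \cite{T1}.

\begin{definition}
A (thick) \textit{generalised quadrangle} consists of a non-empty set of points and a family of subsets, called lines, with the following properties. Two points lie on at most one line. Every line has at least three points and every point lies on at least three lines. A point which is not on a line $L$ is collinear with exactly one point of $L$.

Two points are \textit{opposite} if they are not collinear, and two lines are \textit{opposite} if they are disjoint.
\end{definition}

A standard example is a non-degenerate quadric of Witt index $2$. Here two opposite lines span a projective $3$-space which meets the quadric in a doubly ruled surface. This property can be stated for any quadrangle.

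\begin{definition}
A \textit{grid} is a set of points which has two partitions into lines, its \textit{rulings}, such that every line of one ruling meets every line of the other in one point. A line $L$ is \textit{regular} if for every line $M$ opposite $L$ there is a grid containing $L$ and $M$. Regular points are defined dually.
\end{definition}

Equivalently, $L$ is regular if for every $M$ opposite $L$, a line which meets two transversals of $L$ and $M$ meets all of them. It is an old problem to determine the quadrangles in which every line is regular. Two cases of it have been stated as conjectures.

\begin{conjecture}\label{finite}
A finite generalised quadrangle all of whose lines are regular is one of the quadrics $Q(4,q)$ and $Q^-(5,q)$.
\end{conjecture}

\begin{conjecture}\label{mixed}
A generalised quadrangle all of whose lines and points are regular is a Moufang quadrangle of indifferent (or mixed) type.
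\end{conjecture}

Conjecture \ref{finite} is known for quadrangles of order $(s,s)$, see \cite[5.2.1]{PT}. For its recent status we refer to the introduction of \cite{FT}. Conjecture \ref{mixed} is Problem 8 in Appendix E of \cite{VM}, see also \cite{SVM}.

Regularity has a counterpart in terms of automorphisms.

\begin{definition}
A \textit{symmetry} about a line $L$ is an automorphism which fixes every line meeting $L$. We call $L$ an \textit{axis of symmetry} if the symmetries about $L$ act transitively on $M\setminus L$ for some line $M\ne L$ meeting $L$. (By projection the same is then true for every such line.)
\end{definition}

An axis of symmetry is always regular. The difficulty is to construct automorphisms from regularity alone. For generalised hexagons this was achieved by Ronan \cite{R}, who proved that a hexagon with ideal lines, that is, with distance-$2$-regular points, is Moufang.

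For quadrangles the known results need further hypotheses. They are usually stated in the dual setting, as conditions on the dual net attached to a regular point. Schroth \cite{S} showed that a quadrangle is symplectic if all its points are regular and all these dual nets are dual affine planes. Thas and Van Maldeghem \cite{TVM} treated finite quadrangles whose dual nets satisfy the axiom of Veblen and Young. The result closest to ours is due to Struyve and Van Maldeghem.

\begin{theorem}[\cite{SVM}, Main Result 2]
A generalised quadrangle is of indifferent type if and only if all its points and lines are regular and the dual net of every point satisfies the little Desargues axiom.
\end{theorem}

We will assume only that the lines are regular. In this generality no counting argument is available, and the axiom of Veblen and Young is not a consequence of the hypothesis, since it fails in some quadrangles of indifferent type \cite{SVM}. We have two main results.

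\begin{maintheorem}
Let $\Gamma$ be a generalised quadrangle in which every line is regular. Then every line of $\Gamma$ is an axis of symmetry, and $\Gamma$ is a Moufang quadrangle.
\end{maintheorem}

\begin{maintheorem}
Up to duality, the generalised quadrangles in which every line is regular are exactly the following Moufang quadrangles, in the notation of \cite{TW}:
\begin{enumerate}
\item $\mathcal{Q}_{\mathcal{Q}}(K,L_0,q)$ for an anisotropic quadratic space $(K,L_0,q)$ with $L_0\neq 0$,
\item $\mathcal{Q}_{\mathcal{I}}(K,K_0,\sigma)$ for an involutory set $(K,K_0,\sigma)$,
\item $\mathcal{Q}_{\mathcal{D}}(K,K_0,L_0)$ for an indifferent set $(K,K_0,L_0)$.
\end{enumerate}
\end{maintheorem}

Both conjectures above are special cases, see \ref{conjectures}. The proof of Main Theorem 1 is elementary and self-contained. The classification of Tits and Weiss is needed only for Main Theorem 2.

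Here is an outline. Chapter 2 collects facts about grids, projectivities and Latin squares. In chapter 3 we fix a point $a$ and show that the points opposite $a$ form a quotient of a Hamming graph, with one coordinate for each line through $a$. Coverings of this kind are familiar from rectagraphs \cite[4.3]{BCN} and from Tits' local approach to buildings \cite{T2}. A non-trivial deck transformation changes at least four coordinates of every vertex. We call it a \textit{word} if it changes exactly four coordinates of some vertex. In chapters 4 and 5 we use two commuting groups of projectivities to attach abelian groups to every three-dimensional subcube. Chapter 6 compares these groups for different cubes. In chapter 7 we deduce that a word acts trivially on all but four coordinates, and a commutator argument then shows that the groups do not depend on the cube. In chapter 8 we see that they are the groups of symmetries.

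\subsection*{Notation}
\begin{itemize}
\item Permutations and projectivities act on the right.
\item For a group $A$ we write $A^*=A\setminus\{1\}$.
\item We often use that a transitive abelian permutation group is sharply transitive and equal to its centraliser in the symmetric group.
\end{itemize}

\chapter{Preliminaries}

Until the end of the proof of Main Theorem 1, $\Gamma$ is a generalised quadrangle in which every line is regular.

\section{Grids}

\begin{lemma}\label{grids}
\begin{enumerate}
\item Lines which meet pairwise have a common point.
\item A line which contains two points of a grid belongs to one of its rulings.
\item Two opposite lines lie in exactly one grid, namely the union of their transversals.
\item If $M,N$ are distinct lines through a point $w$ and $x$ is opposite $w$, then exactly one grid contains $M$, $N$ and $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) hold because $\Gamma$ contains no triangles, and (c) follows from (b). In (d), the line $M'$ through $x$ which meets $M$ is opposite $N$. A grid contains $M$, $N$ and $x$ if and only if it contains $M'$ and $N$.
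\end{proof}

\section{Projectivities}

For opposite points $x,y$ let $[x,y]$ be the bijection which sends a line through $x$ to the line through $y$ meeting it. Its inverse is $[y,x]$. We write $[x,y,z]=[x,y][y,z]$, and so on.

\begin{lemma}\label{proj}
\begin{enumerate}
\item Let $M,N$ be distinct lines through $w$, and let $x,x'\in M\setminus\{w\}$. Then $[x,y,x']$ is the same for all $y\in N\setminus\{w\}$.
\item If $x,y,z$ are pairwise opposite, then $[x,y,z,x]^2=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item The line $M$ is mapped to itself. Any other line $K$ through $x$ is opposite $N$. The grid through $K$ and $N$ contains $M$, and $K$ is mapped to the line through $x'$ in the ruling of $K$. This line does not depend on $y$.
\item Let $K$ be a line through $x$ with successive images $K_y,K_z,K'$, and suppose $K'\ne K$. Then the common point of $K_y$ and $K_z$ is opposite $x$. By \ref{grids}(d) there is a grid containing $K_y$, $K_z$ and $x$. Its two lines through $x$ are $K$ and $K'$. Each of $[x,y]$, $[y,z]$, $[z,x]$ interchanges the two rulings, so their product interchanges $K$ and $K'$. \qedhere
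\end{enumerate}
\end{proof}

\section{Latin squares}

A \textit{Latin square} is a map $q:U\times V\to C$ which is bijective in each variable. For $v,v'\in V$ define $\tau_{v,v'}\in\Sym U$ by
$$q(u,v)=q(u\tau_{v,v'},v'),$$
and let $T(q)$ be the set of all these permutations. We say that $q$ satisfies the \textit{Reidemeister condition} if two elements of $T(q)$ which agree at one point are equal. The next lemma is classical in web geometry.

\begin{lemma}\label{latin}
Suppose that $q$ satisfies the Reidemeister condition.
\begin{enumerate}
\item $T(q)$ is a sharply transitive group.
\item For $c\in C$ define $\sigma^c:U\to V$ by $q(u,u\sigma^c)=c$. For fixed $c_0$, the permutations $\sigma^c(\sigma^{c_0})^{-1}$ form the centraliser of $T(q)$ in $\Sym U$.
\item Suppose that $T(q)$ is abelian. Then there is an isomorphism $\tau\mapsto\bar\tau$ from $T(q)$ onto a sharply transitive group $A(q)\le\Sym C$ such that $q(u\tau,v)=q(u,v)\bar\tau$ for all $u,v$. The group $A(q)$ consists of the maps $q(u,v)\mapsto q(u',v)$ for fixed $u,u'$. It also consists of the maps $q(u,v)\mapsto q(u,v')$ for fixed $v,v'$.
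\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item For fixed $v$ the set $\{\tau_{v,v'}\mid v'\in V\}$ is sharply transitive, so it is all of $T(q)$. Now use $\tau_{v,v'}\tau_{v',v''}=\tau_{v,v''}$.
\item Fix $v_0$ and define $u_c$ by $q(u_c,v_0)=c$. Then $u_c\tau_{v_0,v}\sigma^c=v$. Hence $\sigma^c(\sigma^{c_0})^{-1}$ maps $u_c\tau$ to $u_{c_0}\tau$ for all $\tau\in T(q)$. These are precisely the elements of the centraliser.
\item Define $\bar\tau$ by the required formula for $v=v_0$. The formula then holds for all $v$, since $\tau$ commutes with $\tau_{v,v_0}$. This gives the first description of $A(q)$. The second follows from $q(u,v')=q(u,v)\bar\tau_{v',v}$. \qedhere
\end{enumerate}
\end{proof}

\section{Moufang quadrangles}

Let $(x_i)_{i\in\mathbb{Z}/8\mathbb{Z}}$ be a circuit in the incidence graph of a generalised quadrangle. Let $U_i$ be the group of automorphisms fixing all neighbours of $x_{i+1}$, $x_{i+2}$ and $x_{i+3}$. It acts freely on the neighbours of $x_i$ other than $x_{i+1}$. The quadrangle is \textit{Moufang} if this action is transitive for all circuits and all $i$. In that case the automorphism group is transitive on points and on lines, see \cite[chapters 3 and 4]{TW}.

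\begin{theorem}[\cite{TW}, (16.2)--(16.4) and (21.8)--(21.10)]\label{TW}
A Moufang quadrangle satisfies $[U_i,U_{i+2}]=1$ for some $i$ if and only if it belongs, up to duality, to one of the three families in Main Theorem 2. It satisfies $[U_i,U_{i+2}]=1$ for all $i$ if and only if it is of indifferent type.
\end{theorem}

\chapter{Charts and words}

From now on we fix a point $a$. Let $L_i$, $i\in I$, be the lines through $a$, set $P_i=L_i\setminus\{a\}$, and let $X$ be the set of points opposite $a$. For $x\in X$ let $p_i(x)\in P_i$ be the point of $L_i$ collinear with $x$.

A line which does not contain $a$ meets exactly one line $L_i$, and all its other points lie in $X$. We say that it has \textit{type} $i$, and we call its intersection with $X$ an \textit{$i$-line}. For $i\ne j$, an \textit{$ij$-plane} is the intersection of $X$ with a grid containing $L_i$ and $L_j$.

\begin{lemma}\label{planes}
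\begin{enumerate}
\item Every $x\in X$ lies in exactly one $ij$-plane $E$. The map $(p_i,p_j):E\to P_i\times P_j$ is bijective. The fibres of $p_i$ on $E$ are $i$-lines, and those of $p_j$ are $j$-lines.
\item Two $i$-lines on which $p_i$ takes different values lie in a common $ij$-plane for exactly one $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from \ref{grids}(d). In (b) the two corresponding lines of $\Gamma$ are opposite. The grid through them contains their transversal $L_i$, and hence exactly one further line through $a$.
\end{proof}

Choose $o\in X$, let $S_i$ be the $i$-line through $o$, and set
$$H=\Big\{s\in\prod_{i\in I}S_i \ \Big|\ s_i=o\text{ for all but finitely many }i\Big\}.$$
For $s,t\in H$ and $J\subseteq I$ we set
$$D(s,t)=\{i\mid s_i\ne t_i\},\qquad R_J(s)=\{t\in H\mid D(s,t)\subseteq J\}.$$
We write $R_{ij}(s)$ for $R_{\{i,j\}}(s)$, and so on. The elements of $R_i(s)$ are the \textit{$i$-shifts} of $s$. If $|J|=3$, we call $R_J(s)$ a \textit{cube} with \textit{directions} $J$. A permutation of $S_i$ acts on $H$ by changing only the $i$-th coordinate.

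\begin{definition}
A \textit{chart} is a map $\omega:H\to X$ which, for all $s$ and $i$, maps $R_i(s)$ bijectively onto the $i$-line through $\omega(s)$.
\end{definition}

\begin{prop}\label{charts}
Let $s\in H$ and $x\in X$. For every $i$ let $\beta_i$ be a bijection from $R_i(s)$ onto the $i$-line through $x$ with $\beta_i(s)=x$. Then exactly one chart extends all the maps $\beta_i$.
\end{prop}
\begin{proof}
For $t\in H$ let $t^i$ be obtained from $t$ by replacing $t_i$ with $s_i$. A chart must satisfy the following condition.
\begin{itemize}
\item[$(*)$] For all $i\in D(s,t)$, the point $\omega(t)$ lies on the $i$-line $M_i$ through $\omega(t^i)$ and is different from $\omega(t^i)$.
\end{itemize}
We show by induction on $|D(s,t)|$ that there is exactly one way to define $\omega(t)$ subject to $(*)$. For $|D(s,t)|\le1$ the value is prescribed. Let $i,j\in D(s,t)$ be distinct. The points $\omega(t^i)$ and $\omega(t^j)$ lie on the $j$-line and the $i$-line through $\omega(t^{ij})$ respectively, and they differ from this point. Hence $M_i$ and $M_j$ lie in one $ij$-plane, where they meet in a point different from $\omega(t^i)$ and $\omega(t^j)$. By \ref{grids}(a) all the $M_i$ pass through one point, and this is $\omega(t)$.

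It remains to show that $R_i(t)$ is mapped bijectively onto an $i$-line. We may assume $t_i=s_i$, and we use induction on $|D(s,t)|$ again. The case $t=s$ is clear, so let $j\in D(s,t)$. For $r\in R_i(t)$, the point $\omega(r)$ lies on the $i$-line through $\omega(t)$ and on the $j$-line through $\omega(r^j)$. The $i$-lines through $\omega(t)$ and $\omega(t^j)$ lie in one $ij$-plane, whose $j$-lines match their points bijectively. So the claim for $t$ follows from the claim for $t^j$.
\end{proof}

We fix a chart $\omega$ and set $\ell_i=p_i\circ\omega:H\to P_i$. By \ref{planes}(a), $\ell_i$ does not depend on the $i$-th coordinate and is bijective in each of the other coordinates. Let $\Pi$ be the group of all $\pi=(\pi_i)\in\prod_i\Sym S_i$ such that $H\pi=H$ and $\omega(s\pi)=\omega(s)$ for all $s\in H$.

\begin{lemma}\label{deck}
\begin{enumerate}
\item $\omega$ maps $R_{ij}(s)$ bijectively onto the $ij$-plane through $\omega(s)$.
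\item If $\omega(s)=\omega(t)$ and $|D(s,t)|\le3$, then $s=t$.
\item If $\omega(s)=\omega(t)$, then there is exactly one $\pi\in\Pi$ with $s\pi=t$.
\item $\omega$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item This follows from \ref{planes}(a).
\item By (a) we may assume $|D(s,t)|=3$. Changing these three coordinates one after the other would give a triangle in $\Gamma$.
\item The chart maps $R_i(s)$ and $R_i(t)$ bijectively onto the same $i$-line. This determines $\pi_i$, and we have $s_i\pi_i=t_i$. Hence $H\pi=H$. The map $r\mapsto\omega(r\pi)$ is a chart which agrees with $\omega$ on all $R_i(s)$, so it equals $\omega$ by \ref{charts}.
\item It suffices to show that $X$ is connected under collinearity. Let $x,y\in X$ and $i\ne j$. After moving $x$ along its $j$-line we may assume $p_i(x)\ne p_i(y)$. Then $y$ is collinear with a point of the $i$-line through $x$. \qedhere
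\end{enumerate}
\end{proof}

\begin{definition}
An element $\pi\in\Pi$ is a \textit{word at} $s$ if $J=D(s,s\pi)$ has exactly four elements. We call $J$ the \textit{type} of $\pi$.
\end{definition}

By \ref{deck}(b) and (c), a word of type $J$ at $s$ is a word of type $J$ at every element of $R_J(s)$. Thus $\pi_i$ has no fixed point for $i\in J$, while it has one for $i\notin J$. In particular the type depends only on $\pi$. We will use these facts without further comment.

Since $a$ was arbitrary, there are charts for every other point as well. We need this in the following form.

\begin{lemma}\label{fourgrids}
Let $L,M,N$ be distinct lines through a point $p$. Let $G_1,G_1'$ be grids containing $L$ and $M$, and let $G_2,G_2'$ be grids containing $L$ and $N$. If each of $G_1\cap G_2$, $G_1'\cap G_2$ and $G_1\cap G_2'$ contains a point opposite $p$, then so does $G_1'\cap G_2'$.
\end{lemma}
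\begin{proof}
We may assume $p=a$ and $(L,M,N)=(L_i,L_j,L_k)$. Let $\omega(s)\in G_1\cap G_2$. By \ref{deck}(a) there are $t\in R_{ik}(s)$ with $\omega(t)\in G_1'$ and $t'\in R_{ij}(s)$ with $\omega(t')\in G_2'$. The set $R_{ij}(t)\cap R_{ik}(t')$ is not empty, and $\omega$ maps it into $G_1'\cap G_2'$.
\end{proof}

\chapter{On the projectivities of a plane}

In chapters 4 to 7 we assume that lines have at least four points, so that $|P_i|=|S_i|\ge3$. The symbols $1$ and $2$ denote two arbitrary distinct elements of $I$, and we set $I'=I\setminus\{1,2\}$. We identify $I$ with the set of lines through $a$.

Let $E$ be a $12$-plane. For $u\in P_1$ and $v\in P_2$ let $E(u,v)$ be the point of $E$ with $p_1=u$ and $p_2=v$. For $u,\tilde u\ne u'$ in $P_1$ and $v,\tilde v\ne v'$ in $P_2$ we define
\begin{align*}
F_E(u,v;u',v')&=[a,E(u,v),E(u',v'),a],\\
\lambda_E(u,\tilde u;u')&=[a,E(u,v),u',E(\tilde u,\tilde v),a],\\
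\kappa_E(v,\tilde v;v')&=[a,E(u,v),v',E(\tilde u,\tilde v),a].
\end{align*}
By \ref{proj}(a), the second expression is the same for all $v,\tilde v\in P_2$, and the third is the same for all $u,\tilde u\in P_1$. All three preserve $\{1,2\}$, and we regard them as permutations of $I'$. Let $\Lambda_E$ be the group generated by all the $\lambda_E$, and let $K_E$ be the group generated by all the $\kappa_E$.

\begin{lemma}\label{F}
Let $x=E(u,v)$, $y=E(u',v')$ and $F=F_E(u,v;u',v')$.
\begin{enumerate}
\item $F=F^{-1}=F_E(u',v';u,v)$.
\item $kF=m$ if and only if the line of type $k$ through $x$ meets the line of type $m$ through $y$. In particular, $kF=k$ if and only if $p_k(x)=p_k(y)$.
\item $F_E(\tilde u,v;u',v')=F\lambda_E(u,\tilde u;u')$ and $F_E(u,\tilde v;u',v')=F\kappa_E(v,\tilde v;v')$.
\item $\Lambda_E$ and $K_E$ centralise each other.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is \ref{proj}(b), and (b) holds by definition. Let $\tilde x=E(\tilde u,v)$. The line through $y$ and $u'$ meets the $2$-line through $x$ and $\tilde x$. So (a) and \ref{proj}(a) give
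$$F\,F_E(\tilde u,v;u',v')=[a,x,y,\tilde x,a]=[a,x,u',\tilde x,a]=\lambda_E(u,\tilde u;u').$$
The other formula in (c) is symmetric. Applying the two formulas in either order, we get $F\lambda\kappa=F_E(\tilde u,\tilde v;u',v')=F\kappa\lambda$ for $\lambda=\lambda_E(u,\tilde u;u')$ and $\kappa=\kappa_E(v,\tilde v;v')$. This proves (d).
\end{proof}

For $k\in I'$ the map $q_k(u,v)=p_k(E(u,v))$ is a Latin square.

\begin{prop}\label{orbits}
Let $k\in I'$.
\begin{enumerate}
\item $k\Lambda_E=kK_E$. We denote this orbit by $O_E(k)$.
\item An element of $\Lambda_E$ which fixes $k$ fixes every element of $O_E(k)$.
\item $kF_E(u,v;u',v')\in O_E(k)$.
\end{enumerate}
\end{prop}
\begin{proof}
\begin{enumerate}
\item Given $u,\tilde u\ne u'$, choose $v,\tilde v,v'$ with $q_k(u,v)=q_k(\tilde u,\tilde v)=q_k(u',v')$. Then $v,\tilde v\ne v'$, and both $F_E(u,v;u',v')$ and $F_E(\tilde u,\tilde v;u',v')$ fix $k$. By \ref{F}(c), $\lambda_E(u,\tilde u;u')\kappa_E(v,\tilde v;v')$ fixes $k$. Since the two groups commute, this implies $k\Lambda_E\subseteq kK_E$. The other inclusion is symmetric.
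\item This follows from (a) and \ref{F}(d).
\item Choose $\tilde u$ with $q_k(\tilde u,v)=q_k(u',v')$. Then $kF_E(u,v;u',v')=k\lambda_E(\tilde u,u;u')$. \qedhere
\end{enumerate}
\end{proof}

\begin{prop}\label{groups}
The Latin square $q_k$ satisfies the Reidemeister condition. For the group $A_1(E,k):=T(q_k)\le\Sym P_1$ we have:
\begin{enumerate}
\item $kF_E(u,v;u',v')=kF_E(\tilde u,v;\tilde u',v')$ if and only if there is $\alpha\in A_1(E,k)$ with $u'=u\alpha$ and $\tilde u'=\tilde u\alpha$.
\item $A_1(E,m)=A_1(E,k)$ for all $m\in O_E(k)$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider ordered pairs of distinct elements of $P_1$. Since $|P_1|\ge3$, one can pass from one such pair $(u,u')$ to any other $(\tilde u,\tilde u')$ by changing one entry at a time. By \ref{F}(a) and (c) there is therefore $h\in\Lambda_E$ with
$$F_E(\tilde u,v;\tilde u',v')=F_E(u,v;u',v')\,h\qquad\text{for all }v\ne v'.$$
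By \ref{orbits}, the equation in (a) holds if and only if $h$ is trivial on $O_E(k)$. So this equation defines an equivalence relation on pairs which depends neither on $(v,v')$ nor on the choice of $k$ within its orbit.

For $v\ne v'$, the graph of $\tau_{v,v'}$ is the set of pairs with $kF_E(u,v;u',v')=k$, so it is an equivalence class. This gives the Reidemeister condition. Since $T(q_k)$ is transitive, the classes are exactly the graphs of its non-trivial elements. Now (a) and (b) follow.
\end{proof}

Interchanging $1$ and $2$ gives a group $A_2(E,k)\le\Sym P_2$ with the analogous properties. We set $A(E,k)=A_1(E,k)\times A_2(E,k)$.

\chapter{The translation groups of a cube}

We first express the maps $F_E$ in terms of words.

\begin{lemma}\label{words}
Let $D(s,s')=\{1,2\}$, $\omega(s)=E(u,v)$ and $\omega(s')=E(u',v')$. Let $k,m\in I'$ be distinct. Then $kF_E(u,v;u',v')=m$ if and only if there is a word $\pi$ of type $\{1,2,k,m\}$ at $s$ with $s'=s\pi_1\pi_2$. In this case $m\in O_E(k)$.
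\end{lemma}
\begin{proof}
By \ref{F}(b), the equation says that the $k$-line through $\omega(s)$ meets the $m$-line through $\omega(s')$. This means that $\omega(t)=\omega(s)$ for some $t\in R_{km}(s')$. Now apply \ref{deck}(b), (c) and \ref{orbits}(c).
\end{proof}

For a cube $Z=R_{ijk}(s)$ we define
$$T_i(Z)=\{1\}\cup\{\pi_i\mid \pi\text{ is a word at }s\text{ whose type contains }i,j,k\}.$$
This subset of $\Sym S_i$ does not depend on the choice of $s$ in $Z$.

\begin{prop}\label{cube}
Let $Z$ be a cube with directions $i,j,k$.
\begin{enumerate}
\item $T_i(Z)$ is a sharply transitive abelian group.
\item There is an isomorphism $\tau\mapsto\tau^{(j)}$ from $T_i(Z)$ onto a sharply transitive group $A_j(Z)\le\Sym P_j$ such that $\ell_j(t\tau)=\ell_j(t)\tau^{(j)}$ for all $t\in Z$. The group $A_j(Z)$ is the group $A(q)$ of the Latin square $q=\ell_j:S_i\times S_k\to P_j$ given by $Z$. It is also the image of $T_k(Z)$.
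\item If $Z=R_{12k}(s)$ and $E$ is the $12$-plane through $\omega(s)$, then $A(E,k)=A_1(Z)\times A_2(Z)$.
\item Suppose there is a word of type $J$ at $s$. Then the groups $T_i(Z)$ and $A_j(Z)$ and the maps $\tau\mapsto\tau^{(j)}$ are the same for all cubes $Z\subseteq R_J(s)$ for which they are defined.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Z=R_{12k}(s)$ and $\omega(s)=E(u,v)$. On $R_{12}(s)$ we identify $S_2$ with $P_1$ by $\ell_1$, and $S_1$ with $P_2$ by $\ell_2$. Then $\ell_k$ becomes $q_k$. We claim that $T_2(Z)=T(q_k)$.

If $\pi$ is a word of type $\{1,2,k,m\}$ at $s$, then $kF_E(w,v;w\pi_2,v\pi_1)=m$ for all $w\in P_1$ by \ref{words}. Hence $\pi_2\in T(q_k)$ by \ref{groups}(a). Conversely, let $\tau\in T(q_k)^*$. Since $|P_2|\ge3$, there is $v'\ne v$ with $q_k(u\tau,v')\ne q_k(u,v)$. By \ref{words} there is a word $\pi$ at $s$ whose type contains $1,2,k$ such that $u\pi_2=u\tau$. So $\pi_2=\tau$, and the claim is proved.

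Since the labelling was arbitrary, $T_i(Z)$ is in all cases the group $T(q)$ of the Latin square $\ell_k:S_i\times S_j\to P_k$, and also that of $\ell_j:S_i\times S_k\to P_j$.
\begin{enumerate}
\item It remains to prove commutativity. Choose $c_i\in P_i$, $c_j\in P_j$ and $c_k\in P_k$; these points are pairwise opposite. As in \ref{latin}(b), the equations $\ell_k=c_k$, $\ell_i=c_i$ and $\ell_j=c_j$ on $Z$ define bijections
$$S_i\xrightarrow{\ \sigma^{c_k}\ }S_j\xrightarrow{\ \sigma^{c_i}\ }S_k\xrightarrow{\ \sigma^{c_j}\ }S_i.$$
Let $\varepsilon$ be their product. By \ref{deck}(b), $\omega$ is injective on $Z$. So the $j$-lines $\omega(R_j(t))$ with $t\in Z$ and $\ell_j(t)=c_j$ are parametrised by $t_i\in S_i$. The projectivity $[c_j,c_k,c_i,c_j]$ permutes the corresponding lines as $\varepsilon$ does. Hence $\varepsilon^2=1$ by \ref{proj}(b).

Now let $c_k$ vary. By \ref{latin}(b) we get $(\gamma\varepsilon)^2=1$ for all $\gamma$ in the centraliser of $T_i(Z)$. So $\varepsilon$ inverts this transitive group, which is therefore abelian and equal to $T_i(Z)$.
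\item This is \ref{latin}(c).
\item This follows from the claim above.
\item Let $J=\{i,j,k,m\}$ and $t\in R_J(s)$. By \ref{words}, \ref{groups}(b) and the claim, we have $T_i(R_{ijk}(t))=T_i(R_{ijm}(t))$. So all cubes in $R_J(s)$ which contain $t$ and have direction $i$ give the same group. Two elements of $R_J(s)$ which differ in one coordinate lie in a common cube of $R_J(s)$ having $i$ and $j$ among its directions. Hence this group $T_i$ does not depend on $t$. For the same reason, the permutation of $P_j$ induced by $\tau\in T_i$ through the bijection $\ell_j:R_i(t)\to P_j$ does not depend on $t$. \qedhere
\end{enumerate}
\end{proof}

We write $A_i(s;j,k)$ for $A_i(R_{ijk}(s))$. The next lemma shows how two components of a word determine a third.

\begin{lemma}\label{third}
Let $\pi$ be a word of type $\{1,2,k,m\}$ at $s$. Let $\omega(s)=E(u,v)$ and $\omega(s\pi_1\pi_2)=E(u',v')$, and define $u_0$ by $kF_E(u_0,v;u',v')=k$. Then the equation
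\begin{equation}\label{eqthird}
k\lambda_E(u',u;c)=k\lambda_E(u_0,u;u')
\end{equation}
has exactly one solution $c\in P_1\setminus\{u,u'\}$. It is $c=u'\pi_k^{(1)}$, computed in $R_{12k}(s)$.
\end{lemma}
\begin{proof}
The right-hand side is $kF_E(u,v;u',v')=m$. Let $y_c$ be the point with $p_1(y_c)=c$ on the $k$-line through $E(u',v')$. The left-hand side is the type of the line through $\omega(s)$ which meets the line $cy_c$. So \eqref{eqthird} holds if and only if $y_c$ lies in the $1m$-plane through $\omega(s)$. By \ref{grids}(b) this plane contains at most one point of a $k$-line. It does contain $\omega(s\pi_1\pi_2\pi_k)$, and $\ell_1(s\pi_1\pi_2\pi_k)=u'\pi_k^{(1)}$. This value differs from $u'$ and from $u$, since $\pi_k$ and $\pi_m$ have no fixed points.
\end{proof}

\chapter{Equivalent planes}

\begin{definition}
Let $E,E'$ be $12$-planes and $k,n\in I'$.
\begin{enumerate}
\item We write $E\equiv_kE'$ if $kF_E(u,v;u',v')=kF_{E'}(u,v;u',v')$ for all arguments.
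\item We call $E'$ an \textit{$n$-shift} of $E$ if some $n$-line meets both $E$ and $E'$.
\end{enumerate}
\end{definition}

If $E'$ is an $n$-shift of $E$ and $\omega(s)\in E$, then by \ref{deck}(a) there is an $n$-shift $t$ of $s$ with $\omega(t)\in E'$.

The relation $\equiv_k$ is an equivalence relation. By \ref{F}(b), $E\equiv_kE'$ implies $A(E,k)=A(E',k)$. We now give a test for this relation. Let $\omega(s)\in E$ and let $\pi$ be a word of type $\{1,2,k,m\}$ at $s$. Set $\alpha=\pi_2^{(1)}$ and $\beta=\pi_1^{(2)}$, computed in $R_{12k}(s)$. We say that $\pi$ \textit{fits} $E'$ if
$$kF_{E'}(u,v;u\alpha,v\beta)=m\qquad\text{for all }u,v.$$
By \ref{words}, $\pi$ fits $E$.

\begin{lemma}\label{test}
Let $\omega(s)\in E$.
\begin{enumerate}
\item $E\equiv_kE'$ if and only if every word at $s$ whose type contains $1,2,k$ fits $E'$.
\item Let $t$ be an $n$-shift of $s$ with $\omega(t)\in E'$, and suppose that $A(E,n)=A(E,k)$. Let $\pi,\alpha,\beta$ be as above. Then
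\begin{equation}\label{eqshift}
r\in R_{12}(t),\ \ \omega(r)=E'(u,v)\quad\Longrightarrow\quad\omega(r\pi_1\pi_2)=E'(u\alpha,v\beta).
\end{equation}
Moreover, $\pi$ fits $E'$ if and only if $\pi$ is a word at $t$.
\item If $E'$ is a $k$-shift of $E$, then $E\equiv_kE'$.
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item By \ref{groups}(a) and \ref{words}, the condition says that $kF_{E'}=kF_E$ at all arguments where $kF_E\ne k$. For fixed $u,v,u'$, each of the two functions takes the value $k$ for exactly one $v'$. So they agree there as well.
\item We have $t=s\tau$ with $\tau\in T_n(R_{12n}(s))$. If $r\in R_{12}(s)$ and $\omega(r)=E(u,v)$, then $\omega(r\tau)=E'(u\tau^{(1)},v\tau^{(2)})$. The pairs $(\tau^{(1)},\tau^{(2)})$ and $(\alpha,\beta)$ lie in the same abelian group, so \eqref{eqshift} follows.

If $\pi$ is a word at $t$, then it fits $E'$ by \eqref{eqshift} and \ref{words}. Conversely, if $\pi$ fits $E'$, there is a word $\pi'$ of type $\{1,2,k,m\}$ at $t$ with $t\pi_1'\pi_2'=t\pi_1\pi_2$. Then $D(t\pi,t\pi')\subseteq\{k,m,n\}$, and so $\pi=\pi'$ by \ref{deck}.
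\item Apply (b) with $n=k$, and then (a). \qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{compare}
Let $\omega(s)\in E$ and $\omega(t)\in E'$. Suppose that
\begin{itemize}
\item[\rm(i)] $kF_E$ and $kF_{E'}$ take the value $k$ at the same arguments, and
\item[\rm(ii)] $E\equiv_mE'$ for some $m\in O_E(k)\cap O_{E'}(k)$.
\end{itemize}
Let $\pi$ be a word at $s$ and $\vartheta$ a word at $t$, both with types containing $1,2,k$. If $\pi_2^{(1)}=\vartheta_2^{(1)}$ and $\pi_1^{(2)}=\vartheta_1^{(2)}$, then $\pi_k^{(1)}=\vartheta_k^{(1)}$. Here the left-hand sides are computed in $R_{12k}(s)$ and the right-hand sides in $R_{12k}(t)$.
\end{lemma}
\begin{proof}
Given $u,\tilde u\ne c$, choose $v\ne v'$ with $mF_E(u,v;c,v')=m$. Then $m\lambda_E(u,\tilde u;c)=mF_E(\tilde u,v;c,v')$ by \ref{F}(c). So (ii) implies that $m\lambda_E=m\lambda_{E'}$ for all arguments.

After moving $t$ inside $R_{12}(t)$ we may assume that $\omega(s)=E(u,v)$ and $\omega(t)=E'(u,v)$. Apply \ref{third} to both words. The elements $u'$ and $v'$ are the same for both, and so is $u_0$ by (i). By \ref{orbits}(b), equation \eqref{eqthird} is equivalent to the same equation with $m$ in place of $k$, both for $E$ and for $E'$. Hence it has the same solution for the two planes. Thus $u'\pi_k^{(1)}=u'\vartheta_k^{(1)}$. By (i) both permutations lie in the sharply transitive group $A_1(E,k)=A_1(E',k)$, so they are equal.
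\end{proof}

\begin{prop}\label{mshift}
Suppose that there is a word of type $\{1,2,k,m\}$ at $s$, and let $\omega(s)\in E$. Then $E\equiv_kE'$ for every $m$-shift $E'$ of $E$.
\end{prop}
\begin{proof}
Let $t$ be an $m$-shift of $s$ with $\omega(t)\in E'$. By \ref{cube}(d), the cubes $R_{12k}(s)$ and $R_{12k}(t)$ have the same groups $T_i$ and the same maps $\tau\mapsto\tau^{(j)}$. For $\tau_1\in T_1^*$ and $\tau_2\in T_2^*$ we have
$$kF_E\big(u,v;u\tau_2^{(1)},v\tau_1^{(2)}\big)=k\iff\tau_1^{(k)}\tau_2^{(k)}=1,$$
and likewise for $E'$. So condition (i) of \ref{compare} holds. Condition (ii) holds by \ref{words} and \ref{test}(c).

Let $\pi$ be a word of type $\{1,2,k,n\}$ at $s$. By (i) and \ref{words} there is a word $\vartheta$ of some type $\{1,2,k,n'\}$ at $t$ with $\vartheta_1=\pi_1$ and $\vartheta_2=\pi_2$. By \ref{compare} also $\vartheta_k=\pi_k$. Hence $D(t\pi,t\vartheta)\subseteq\{m,n,n'\}$, so $\pi=\vartheta$ is a word at $t$. Since $A(E,m)=A(E,k)$, the claim follows from \ref{test}(a) and (b).
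\end{proof}

The following proposition is the main geometric step.

\begin{prop}\label{dichotomy}
Let $\pi$ be a word of type $\{1,2,k,m\}$ at $s$, and let $\omega(s)\in E$. Let $E'$ be a $12$-plane with $E\not\equiv_kE'$. Then there are $n\in I'$ and an $n$-shift $t$ of $s$ such that $\omega(t)\in E'$ and $\pi$ is a word at $t$.
\end{prop}
\begin{proof}
Set $s'=s\pi_2\pi_k$ and $p=\ell_1(s')$. Since $s\pi=s'\pi_1\pi_m$, the points $\omega(s)$ and $\omega(s')$ lie in one $1m$-plane, and $\ell_1(s)\ne p$. Hence $\omega(s)$ is collinear with a point of the $1$-line of $E'$ on which $p_1=p$. So there are $n$ and an $n$-shift $t$ of $s$ with
$$\omega(t)\in E'\quad\text{and}\quad\ell_1(t)=p.$$
We have $n\ne1,2$ because $E\ne E'$, and $n\ne k,m$ by \ref{test}(c) and \ref{mshift}.

Set $t'=t\pi_2\pi_k$. Then $D(s',t')=\{n\}$, so $\ell_1(t')\ne p$. By \ref{planes}(b), $\omega(t)$ and $\omega(t')$ lie in one $1m'$-plane for some $m'$. Let $r\in R_{1m'}(t')$ with $\omega(r)=\omega(t)$. The set $D(t,r)$ is contained in $\{1,2,k,m'\}$ and contains $2$ or $k$. So these four indices are distinct, and there is a word of type $\{1,2,k,m'\}$ at $t$.

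If $m'=m$, then $D(r,t\pi)\subseteq\{1,m,n\}$. Thus $t\pi=r$, and $\pi$ is a word at $t$.

Suppose that $m'\ne m$. Let $M$ and $N$ be the lines joining $p$ to $\omega(s')$ and to $\omega(t)$ respectively. We consider the grids of the following four planes.
$$\begin{array}{c|c|c|c}
\text{grid}&\text{type}&\text{points}&\text{lines through }p\\ \hline
G_1&1n&\omega(s'),\ \omega(t')&L_1,\ M\\
G_1'&1m&\omega(s'),\ \omega(s)&L_1,\ M\\
G_2&1n&\omega(t),\ \omega(s)&L_1,\ N\\
G_2'&1m'&\omega(t),\ \omega(t')&L_1,\ N
\end{array}$$
If $M=N$, then $G_1'$ and $G_2$ share two $1$-lines with different values of $p_1$, which contradicts $m\ne n$. So $M\ne N$. We have $P_n\subseteq G_1\cap G_2$, $\omega(s)\in G_1'\cap G_2$ and $\omega(t')\in G_1\cap G_2'$, and all these points are opposite $p$. By \ref{fourgrids} there is a point $y\in G_1'\cap G_2'$ opposite $p$. Since $y\notin L_1$ and $m\ne m'$, we have $y\in X$.

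Let $E''$ be the $12$-plane through $y$. The $1$-line through $y$ meets the $m$-line through $\omega(s)$ and the $m'$-line through $\omega(t)$. So $E''$ is an $m$-shift of $E$ and an $m'$-shift of $E'$. Now \ref{mshift} gives $E\equiv_kE''\equiv_kE'$, a contradiction.
\end{proof}

\begin{coro}\label{types}
If there is a word of type $J$ at some element of $H$, then there is a word of type $J$ at every element of $H$.
\end{coro}
\begin{proof}
Let $J=\{1,2,k,m\}$ be the type of a word at $s$, and let $t\in H$. Let $E$ and $E'$ be the $12$-planes through $\omega(s)$ and $\omega(t)$. Then $kF_{E'}$ takes the value $m$. This is clear if $E\equiv_kE'$, and it follows from \ref{dichotomy} otherwise. By \ref{words} there is a word of type $J$ at some element of $R_{12}(t)$, and hence at $t$.
\end{proof}

\begin{theorem}\label{transitive}
Let $\omega(s)\in E$, and let $k,n\in I'$ be distinct with $A(E,k)=A(E,n)$.
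\begin{enumerate}
\item $E\equiv_kE'$ for every $n$-shift $E'$ of $E$.
\item Every word at $s$ whose type contains $1,2,k$ is a word at every $n$-shift of $s$.
\item $A_1(s;k,n)=A_1(E,k)$.
\end{enumerate}
\end{theorem}
\begin{proof}
\begin{enumerate}
\item Suppose that $E\not\equiv_kE'$, and let $\pi$ be a word at $s$ whose type contains $1,2,k$. By \ref{dichotomy} there are $n'$ and an $n'$-shift $t$ of $s$ such that $\omega(t)\in E'$ and $\pi$ is a word at $t$. The $n$-line through $\omega(t)$ meets $E$ in a point $y$. If $y=\omega(s)$, then $n'=n$. Otherwise $y$ and $\omega(s)$ are opposite, since both are collinear with $\omega(t)\notin E$. Then $[a,\omega(s),y,a]$ maps $n'$ to $n$. In both cases $n'\in O_E(n)$, so $A(E,n')=A(E,k)$. By \ref{test}(b), $\pi$ fits $E'$. Since $\pi$ was arbitrary, \ref{test}(a) gives $E\equiv_kE'$, a contradiction.
\item This follows from (a) and \ref{test}.
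\item Let $\tau\in T_n(R_{12n}(s))$, and let $\gamma=\tau^{(1)}$, computed in this cube. Then $\gamma$ is an arbitrary element of $A_1(E,k)$. Let $\sigma\in T_k(R_{12k}(s))^*$, say $\sigma=\pi_k$ for a word $\pi$ at $s$ whose type contains $1,2,k$. By (b), $\pi$ is a word at $s\tau$. By \eqref{eqshift}, the permutations $\pi_2^{(1)}$ and $\pi_1^{(2)}$ are the same in $R_{12k}(s)$ and in $R_{12k}(s\tau)$. By (a) we can apply \ref{compare} with $m=k$, so $\sigma^{(1)}$ is the same in both cubes as well. Therefore
$$\ell_1(s\sigma\tau)=\ell_1(s\tau)\sigma^{(1)}=\ell_1(s)\gamma\sigma^{(1)}=\ell_1(s)\sigma^{(1)}\gamma=\ell_1(s\sigma)\gamma.$$
This also holds for $\sigma=1$. By \ref{latin}(c) and \ref{cube}(b) we get $\gamma\in A_1(s;k,n)$. Both groups are sharply transitive, so they are equal. \qedhere
\end{enumerate}
\end{proof}

\chapter{The support of a word}

We will show that a word acts trivially on all coordinates outside its type. The first step is to see what would happen otherwise.

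\begin{lemma}\label{failure}
Let $\pi$ be a word of type $J$ at $s$, let $n\notin J$, and let $t$ be an $n$-shift of $s$ with $t_n\pi_n\ne t_n$. Then $A_i(t;j,n)=A_i(t;j,k)$ for all distinct $i,j,k\in J$.
\end{lemma}
\begin{proof}
Write $J=\{1,2,3,m\}$ with $i=1$ and $j=m$. By \ref{types} there is a word $\vartheta$ of type $J$ at $t$. By \ref{cube}(d), all cubes $Z\subseteq R_J(t)$ with direction $1$ have the same group $A_1(Z)=:A$. We have to show that $A_1(t;m,n)=A$.

For $z=t\pi_2\pi_3$ we have $\ell_1(z)=\ell_1(z\vartheta_2\vartheta_3\vartheta_m)\ne\ell_1(z\vartheta_2\vartheta_3)$. So at least one of the pairs
$$(r,t')=(t\pi,\ z),\qquad (r,t')=(t\pi\vartheta,\ z\vartheta_2\vartheta_3)$$
satisfies $\ell_1(t')\ne\ell_1(t)$. We fix such a pair. Since $\vartheta_n$ fixes $t_n$, in both cases we have
$$\omega(r)=\omega(t),\qquad r_n\ne t_n,\qquad D(t,t')\subseteq\{2,3\},\qquad D(r,t')\subseteq\{1,m,n\}.$$
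By \ref{planes}(b) there are $m'\ne1$ and $r'\in R_{1m'}(t')$ with $\omega(r')=\omega(t)$. Then
$$D(t,r')\subseteq\{1,2,3,m'\}\quad\text{and}\quad D(r,r')\subseteq\{1,m,n,m'\}.$$
If $m'=m$, then $r=r'$ by \ref{deck}(b), which contradicts $r_n\ne t_n$. So $m'\ne m$.

We claim that $A_1(t;m,m')=A$. This is clear if $m'\in\{2,3\}$. Otherwise $r'\ne t$, so there is a word of type $\{1,2,3,m'\}$ at $t$. Let $E$ be the $12$-plane through $\omega(t)$. Then $m,m'\in O_E(3)$ by \ref{words}, and hence $A(E,m)=A(E,m')$. Now \ref{transitive}(c) gives $A_1(t;m,m')=A_1(E,m)=A$.

If $m'=n$, we are done. If $m'\ne n$, then $r'_n=t_n\ne r_n$. So there is a word of type $\{1,m,n,m'\}$ at $r$, and by \ref{types} there is one at $t$. Thus $A_1(t;m,n)=A_1(t;m,m')=A$ by \ref{cube}(d).
\end{proof}

\begin{theorem}\label{support}
If $\pi$ is a word of type $J$, then $\pi_n=1$ for all $n\notin J$.
\end{theorem}
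\begin{proof}
Let $\pi$ be a word of type $J=\{1,2,k,m\}$ at $s$, and suppose that $\pi_n\ne1$. Choose an $n$-shift $t$ of $s$ with $t_n\pi_n\ne t_n$. Let $E$ and $E'$ be the $12$-planes through $\omega(s)$ and $\omega(t)$. Applying \ref{failure} with $(i,j)=(1,2)$ and with $(i,j)=(2,1)$, we get $A(E',n)=A(E',k)$. We have $E'\equiv_kE$ by \ref{transitive}(a), and $E'\equiv_nE$ by \ref{test}(c). Hence $A(E,n)=A(E,k)$. By \ref{transitive}(b), $\pi$ is a word at $t$. But $D(t,t\pi)$ has five elements.
\end{proof}

\begin{coro}\label{uniform}
For each $i\in I$, the group $T_i(Z)$ is the same for all cubes $Z$ which have $i$ as a direction.
\end{coro}
\begin{proof}
By \ref{support}, a word at one element of $H$ is a word at every element. So $T_i(j,k):=T_i(R_{ijk}(s))$ does not depend on $s$. It suffices to show that $T_i(j,k)=T_i(j,k')$ for distinct $i,j,k,k'$.

Suppose not, and let $\pi$ and $\pi'$ be words of types $\{i,j,k,m\}$ and $\{i,j,k',m'\}$. By \ref{cube}(d), the sets $\{k,m\}$ and $\{k',m'\}$ are disjoint. So by \ref{support} the commutator $[\pi,\pi']\in\Pi$ is trivial in all coordinates other than $i$ and $j$. By \ref{deck}(b) it is trivial. Thus the transitive abelian groups $T_i(j,k)$ and $T_i(j,k')$ centralise each other. Hence they are equal, a contradiction.
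\end{proof}

\chapter{The construction of the symmetries}

If lines have at least four points, let $T_j\le\Sym S_j$ be the group given by \ref{uniform}. If lines have three points, let $T_j=\Sym S_j$, which has order $2$. In both cases $T_j$ is abelian and sharply transitive.

\begin{lemma}\label{global}
Let $\tau\in T_j$.
\begin{enumerate}
\item For every $i\ne j$ there is $\tau^{(i)}\in\Sym P_i$ with $\ell_i(s\tau)=\ell_i(s)\tau^{(i)}$ for all $s\in H$.
\item $\tau$ commutes with $\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f_s:S_j\to P_i$ be the bijection given by the restriction of $\ell_i$ to $R_j(s)$. Part (a) says that $f_s^{-1}\tau f_s$ does not depend on $s$. This is trivial if $|S_j|=2$. Otherwise it follows from \ref{cube}(b), because two elements of $H$ which differ in one coordinate lie in a cube having $i$ and $j$ among its directions.

For $\pi\in\Pi$ we have $f_s=\pi_jf_{s\pi}$. So (a) implies $\pi_j^{-1}\tau\pi_j=\tau$, which proves (b).
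\end{proof}

We can now prove Main Theorem 1.

\begin{theorem}\label{main}
Every line of $\Gamma$ is an axis of symmetry, and $\Gamma$ is Moufang.
\end{theorem}
\begin{proof}
For $\tau\in T_j$ we define a permutation $\hat\tau$ of the points of $\Gamma$. It is the identity on $L_j$, it equals $\tau^{(i)}$ on $P_i$ for $i\ne j$, and on $X$ it is given by $\omega(s)\hat\tau=\omega(s\tau)$. This is well defined by \ref{deck}(c), (d) and \ref{global}(b).

The map $\hat\tau$ fixes every line through $a$ and permutes the $i$-lines for each $i$. By \ref{global}(a) it commutes with all the maps $p_i$. So it is an automorphism of $\Gamma$. It fixes every line of type $j$, and hence it is a symmetry about $L_j$. The group $\hat T_j$ of these symmetries is transitive on $P_i$ for $i\ne j$. Since $a$ and $j$ were arbitrary, every line is an axis of symmetry.

Now let $(x_i)$ be a circuit of length $8$. If $x_2$ is a line, then the symmetries about $x_2$ lie in $U_0$, so $U_0$ is transitive as required. If $x_2$ is a point, we may assume that
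$$(x_0,\ldots,x_4)=(u,L_1,a,L_2,v)\quad\text{with }u\in P_1,\ v\in P_2.$$
Each line through $u$ other than $L_1$ contains exactly one point $x\in X$ with $p_2(x)=v$. The group generated by all the $\hat T_j$ is abelian. It is transitive on $X$, and hence on each $P_i$. An element of this group which maps one such point $x$ to another fixes $u$ and $v$. It therefore fixes $P_1$ and $P_2$ pointwise, so it lies in $U_0$. Thus $\Gamma$ is Moufang.
\end{proof}

\begin{proof}[Proof of Main Theorem 2]
Suppose that all lines of $\Gamma$ are regular. Choose a circuit with $(x_3,x_4,x_5)=(L_1,a,L_2)$. The groups $U_1$ and $U_3$ contain the transitive groups $\hat T_1$ and $\hat T_2$ respectively. Since they act freely, they are equal to these groups. Hence $[U_1,U_3]=1$, and \ref{TW} applies.

Conversely, let $\Gamma$ belong to one of the three families. By \ref{TW} we may assume that $[U_1,U_3]=1$ and, after dualising, that $x_3$ is a line. The group $U_1$ fixes all lines through $x_2$ and $x_4$. It commutes with $U_3$, which is transitive on $x_3\setminus\{x_4\}$. So $U_1$ consists of symmetries, and $x_3$ is an axis of symmetry. By transitivity, every line $L$ is an axis of symmetry.

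Let $M$ be opposite $L$. The symmetries about $L$ fix each transversal $N$ of $L$ and $M$ and are transitive on $N\setminus L$. So $L$ and the images of $M$ cover the union of the transversals, and each of these lines meets every transversal. They are pairwise disjoint because $\Gamma$ has no triangles. Hence this union is a grid, and $L$ is regular.
\end{proof}

\begin{coro}\label{conjectures}
Let $\Gamma$ be a generalised quadrangle in which every line is regular.
\begin{enumerate}
\item If $\Gamma$ is finite, then it is isomorphic to $Q(4,q)$ or $Q^-(5,q)$.
\item If $\Gamma$ has a regular point, then it is of indifferent type.
\end{enumerate}
\end{coro}
\begin{proof}
\begin{enumerate}
\item By \ref{main} and the theorem of Fong and Seitz \cite{FS}, $\Gamma$ is classical or dual classical. Among these quadrangles only $Q(4,q)$ and $Q^-(5,q)$ have regular lines, see \cite[1.3.6 and 3.3.1]{PT}.
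\item By \ref{main} the automorphism group is transitive on points, so all points are regular. The first paragraph of the preceding proof applies to $\Gamma$ and to its dual, and it gives $[U_i,U_{i+2}]=1$ for all $i$. Now apply \ref{TW}. \qedhere
\end{enumerate}
\end{proof}

\backmatter
\end{document}
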